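\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\eps{\varepsilon}
\newcommand\PFR{\operatorname{PFR}}
\newcommand\PGI{\operatorname{PGI}}
\newcommand\Span{\operatorname{span}}

\begin{document}

\title[PFR and PGI(3) over the integers]{A polynomial equivalence between inverse sumset theorems and inverse theorems for the $U^3$ norm over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

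\begin{abstract}
Green and Tao proved that weak forms of the Fre\u{\i}man--Ruzsa conjecture over $\Z$ and of the inverse conjecture for $U^3(\Z/N\Z)$, with losses $\exp(K^{o(1)})$, are equivalent. We prove an equivalence with polynomial losses. The obstructions to uniformity are theta functions attached to Euclidean lattices.

We also show that bracket quadratics cannot serve this purpose, by determining the optimal bound in the inverse theorem for them. A $1$-bounded function with $U^3$ norm at least $1/K$ has correlation $K^{-O(\log\log K)}$ with a bracket quadratic in $O(\log K)$ brackets, and the exponent $\log\log K$ is of the correct order.
\end{abstract}
\maketitle

\section{Introduction}

\textsc{Approximate groups.} A \emph{convex progression of rank $n$} is the image of $B\cap\Z^n$ under a homomorphism $\Z^n\to\Z$, where $B\subset\R^n$ is a symmetric convex body. Its \emph{size} is $|B\cap\Z^n|$. Throughout the paper $K\geq 10$, and $c,C$ are positive constants that may change from line to line.

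\begin{conjecture}[PFR over $\Z$]\label{pfr}
If $A\subset\Z$ is finite and nonempty and $|A+A|\leq K|A|$, then $A$ is covered by $e^D$ translates of a convex progression of rank at most $D$ and size at most $e^D|A|$, where $D=C\log K$.
\end{conjecture}

Lovett and Regev \cite{LR} showed that one cannot require $B$ to be a box, and Manners \cite{Man} showed that one may require it to be an ellipsoid. Sanders \cite{San} obtained $D=\log^C K$, and Raghavan \cite{Rag} has reached $D=C\log K\log\log K$. The analogue over $\F_2^n$ is a theorem of Gowers, Green, Manners and Tao \cite{GGMT}.\medskip

\textsc{Approximate quadratics.} Write $e(t)=e^{2\pi it}$. For $f:\Z/N\Z\to\C$ put
\[V_f(h,\xi):=\E_x f(x+h)\overline{f(x)}e(-\xi x/N),\qquad \|f\|_{U^3}^8=\frac1N\sum_{h,\xi}|V_f(h,\xi)|^4.\]
As in \cite{GT}, $f$ is a \emph{$K$-approximate quadratic} if $|f|\leq1$ and $\|f\|_{U^3}\geq1/K$. It \emph{$\delta$-correlates} with $F$ if $\langle f,F\rangle:=\E_xf(x)\overline{F(x)}$ has modulus at least $\delta$.

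Green and Tao \cite{GT}, and independently Lovett \cite{Lov}, proved that PFR over $\F_2^n$ is equivalent to the polynomial inverse conjecture $\PGI(3)$ for the $U^3$ norm. Over the integers, the main theorem of \cite{GT} compares only weak conjectures, with dimension $K^{o(1)}$ and losses $\exp(K^{o(1)})$. These have since become consequences of \cite{San}. Even the formulation of a counterpart to Conjecture \ref{pfr} was left open in \cite{GT}.

One difficulty is that nilsequences of dimension $O(\log K)$ and Lipschitz constant $K^C$ form too large a class. If $K$ is an integer, $d=\lfloor\log K\rfloor$ and $N=K^d$, then \emph{every} $1$-bounded function on $\Z/N\Z$ equals $F(x/K,\dots,x/K^d)$ for an $O(K)$-Lipschitz function $F$ on $(\R/\Z)^d$. An inverse theorem with this class therefore has no polynomial converse. We propose a different class. Write $\rho(v)=e^{-\pi|v|^2}$ and $\rho(X)=\sum_{v\in X}\rho(v)$.

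\begin{definition}[Theta functions]\label{theta}
Let $\Lambda\subset\R^d$ be a lattice of rank $d$, and let $\psi:\Lambda\to\Z/N\Z$ be a surjective homomorphism with kernel $\Lambda_0$. Let $x_0\in\Z/N\Z$, and let $q:\R^d\to\R$ be a polynomial of degree at most $2$. We call
\[\theta(x):=\frac1{\rho(\Lambda_0)}\sum_{v\in\Lambda:\ x_0+\psi(v)=x}\rho(v)e(q(v))\]
a \emph{theta function of genus $d$}.
\end{definition}

These functions are $1$-bounded, by Lemma \ref{gauss}. The genus is the only measure of complexity, and it suffices for a polynomial converse.

\begin{proposition}\label{converse}
If $|f|\leq1$ and $f$ $\delta$-correlates with a theta function of genus $d$, then $\|f\|_{U^3}\geq2^{-d}\delta^2$.
\end{proposition}

\begin{conjecture}[$\PGI(3)$ over $\Z/N\Z$]\label{pgi}
For every $N$, each $K$-approximate quadratic on $\Z/N\Z$ $e^{-D}$-correlates with a theta function of genus at most $D$, where $D=C\log K$.
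\end{conjecture}

For a nondecreasing function $\omega$ with $\omega(K)\geq\log K$, let $\PFR(\omega)$ and $\PGI(\omega)$ be the assertions that Conjectures \ref{pfr} and \ref{pgi}, respectively, hold with $D=C\omega(K^C)$ for some $C$. Our first main result is the following.

\begin{theorem}[Equivalence of PFR and PGI(3) over $\Z$]\label{main1}
Conjectures \ref{pfr} and \ref{pgi} are equivalent. More generally, $\PFR(\omega)$ and $\PGI(\omega)$ are equivalent for every such $\omega$.
\end{theorem}

The usual concrete obstructions are built from the fractional part $\{t\}\in I:=(-\frac12,\frac12]$. A \emph{bracket quadratic of rank $d$} is a function
\[\chi(x)=e\big(q(u_1(x),\dots,u_d(x))\big),\qquad u_j(x)=\Big\{\alpha_jx+\beta_j+\sum_{i<j}\gamma_{ij}u_i(x)\Big\},\]
where $0\leq x<N$, the polynomial $q$ has degree at most $2$, and all coefficients are arbitrary real numbers. Call $\chi$ \emph{plain} if all $\beta_j$ and $\gamma_{ij}$ vanish; the plain ones are, up to constant factors, the bracket phase polynomials of \cite{GT}. Our second main result is unconditional.

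\begin{theorem}[Sharp inverse theorem for bracket quadratics]\label{main2}\leavevmode
\begin{enumerate}
\item Every $K$-approximate quadratic on $\Z/N\Z$ $K^{-C\log\log K}$-correlates with a plain bracket quadratic of rank at most $C\log K$.
\item If $K\geq C$ and $N\geq N_0(K)$, there is a $K$-approximate quadratic $f$ on $\Z/N\Z$ such that $|\langle f,\chi\rangle|\leq K^{-c\log\log K}$ for every bracket quadratic $\chi$ of rank at most $c\log K\log\log K$.
\end{enumerate}
\end{theorem}

\emph{Remarks.} By (2), Conjecture \ref{pgi} becomes false if theta functions are replaced by bracket quadratics. The use of random lattices for this was suggested by \cite{LR}. The closest earlier result to (1) is the inverse theorem in \cite{Rag}, for locally quadratic phases on Bohr sets, in which the rank and the logarithm of the loss are $\log K(\log\log K)^{O(1)}$. We do not prove Conjectures \ref{pfr} and \ref{pgi} themselves; the gap remains a factor of $\log\log K$ in $D$.

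The arguments of \cite{GT,GTinv} lose factors of at least $d^d$ in dimension $d$, through small Bohr sets, progressions and partitions of unity. Theorem \ref{main1} permits only $C^d$. We achieve this by using Gaussian weights throughout, with positivity in place of approximate translation invariance.

We use the standard sumset estimates of \cite{TV} freely, including Ruzsa's covering lemma: $A$ is covered by $|A+Y|/|Y|$ translates of $Y-Y$. We also use the packing bound $|2B\cap\Z^n|\leq5^n|B\cap\Z^n|$.

\section{Gaussians on lattices}

A lattice is a discrete subgroup of a Euclidean space. Its determinant and its dual $\Lambda^*$ are taken within its span, and $\det\{0\}=1$. We write $\E_\Lambda$ and $\P_\Lambda$ for expectation and probability with respect to the weights $\rho(v)/\rho(\Lambda)$. If a subspace $E$ is spanned by vectors of $\Lambda$, then $\Lambda/E$ denotes the projection of $\Lambda$ to $E^\perp$.

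For functions on $\Lambda$, write $F\prec T$ if $F=\sum c_j\chi_j$ and $T=\sum a_j\chi_j$, where the $\chi_j$ are characters, $|c_j|\leq a_j$ and $\sum a_j<\infty$. The following estimates are of a type going back to Banaszczyk \cite{Ban}.

\begin{lemma}\label{gauss}
Let $\Lambda$ have rank $n$, and let $t\in\Span\Lambda$.
\begin{enumerate}
\item If $F\prec T$ and $s\geq1$, then $\big|\sum_{v\in\Lambda}\rho((v+t)/s)F(v)\big|\leq s^n\sum_{v\in\Lambda}\rho(v)T(v)$.
\item $\rho(t)\rho(\Lambda)\leq\rho(\Lambda+t)\leq\rho(\Lambda)$, and $\E_\Lambda e(t\cdot v)\geq\rho(t)$.
\item $\P_\Lambda(|v|>r)\leq2^{n/2}e^{-\pi r^2/2}$ for $r\geq0$.
\item $\rho(\Lambda)\geq\rho(\Lambda/E)/\det(\Lambda\cap E)$ if $E$ is spanned by vectors of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Poisson summation gives
\begin{equation}\label{poisson}
\sum_{v\in\Lambda}\rho((v+t)/s)e(\xi\cdot v)=\frac{s^n}{\det\Lambda}\sum_{w\in\Lambda^*+\xi}\rho(sw)e(-w\cdot t).
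\end{equation}
This proves (1) for a single character, and hence in general. The upper bound in (2) is a case of (1). The lower bound follows by pairing $v$ with $-v$, and applying it to $\Lambda^*$ gives the last assertion of (2). For (3), note that $\rho(v)\leq e^{-\pi r^2/2}\rho(v/\sqrt2)$ when $|v|>r$, and use (1). For (4), apply \eqref{poisson} to both sides of $\rho(\Lambda^*)\geq\rho(\Lambda^*\cap E^\perp)$.
\end{proof}

We also need a reverse Minkowski theorem. A lattice is \emph{stable} if it has determinant $1$ and all its sublattices have determinant at least $1$. Regev and Stephens-Davidowitz \cite[\S6]{RS} showed that the slicing conjecture, now a theorem of Klartag and Lehec \cite{KL}, implies that a stable lattice of rank $n$ has covering radius at most $C\sqrt n$.

\begin{lemma}\label{revmink}
Let $\Lambda$ have rank $n$, and let $\Lambda'$ have least determinant among its sublattices of all ranks. Then $\Lambda'=\Lambda\cap\Span\Lambda'$ and $\rho(\Lambda)\leq C^n/\det\Lambda'$.
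\end{lemma}

\begin{proof}
If $L$ is stable of rank $m$, with Voronoi cell $\mathcal V=-\mathcal V$, then
\[1=\sum_{v\in L}\int_{\mathcal V}\rho(v+x)\,dx\geq\rho(L)\min_{\mathcal V}\rho,\]
so $\rho(L)\leq C^m$. The same bound holds whenever all sublattices of $L$ have determinant at least $1$, since a linear contraction then makes $L$ stable \cite[Proposition 2.2]{ERS}.

Let $E=\Span\Lambda'$. Minimality gives $\Lambda'=\Lambda\cap E$. Every primitive sublattice of $\Lambda/E$ or of $(\Lambda')^*$ has determinant $\det\Lambda''/\det\Lambda'\geq1$ for some $\Lambda''\subset\Lambda$. By Lemma \ref{gauss}(2) and \eqref{poisson},
\[\rho(\Lambda)\leq\rho(\Lambda')\rho(\Lambda/E)=\rho((\Lambda')^*)\rho(\Lambda/E)/\det\Lambda'\leq C^n/\det\Lambda'.\qedhere\]
\end{proof}

\section{Deduction of PFR from PGI(3)}

The deduction rests on a lemma which locates the large values of $V_f$.

\begin{lemma}\label{phase}
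Suppose that $|f|\leq1$ and that $f:\Z/N\Z\to\C$ $\delta$-correlates with a theta function of genus $d$. Put $\eps=2^{-d/2}\delta^3$. There are a lattice $\Sigma$ of rank $2d$ and a homomorphism $\iota:\Sigma\to(\Z/N\Z)^2$ such that
\[\E_\Sigma|V_f(\iota x)|\geq\eps\quad\text{and}\quad\P_\Sigma(\iota x=z)\leq\frac1{\eps N}\text{ for all }z.\]
\end{lemma}

This gives $\|f\|_{U^3}^8\geq\eps\,\E_\Sigma|V_f(\iota x)|^4\geq\eps^5$, and Proposition \ref{converse} follows. Before proving the lemma we give its main application.

\begin{proof}[Proof that $\PGI(\omega)$ implies $\PFR(\omega)$]
Let $|A+A|\leq K|A|$. Ruzsa's model lemma \cite[Lemma 5.26]{TV} supplies $N\leq K^C|A|$, a set $S\subset\Z/N\Z$ with $|S|\geq|A|/2$, and a Fre\u{\i}man isomorphism $\phi$ from $S$ to a subset of $A$. Let $M$ be a prime, sufficiently large in terms of $A$, $K$ and the bound $D$ below. We regard $A-A$ as a subset of $\Z/M\Z$. Following \cite{GT,Lov}, consider
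\[f(x,y)=1_S(x)e(\phi(x)y/M)\]
on the cyclic group $\Z/N\Z\times\Z/M\Z$. On any three-dimensional parallelepiped in the support, $\phi(x)y$ is a product of two affine functions, so its alternating sum vanishes modulo $M$. Hence $\|f\|_{U^3}=\|1_S\|_{U^3}\geq|S|/N\geq K^{-C}$.

Apply $\PGI(\omega)$ and Lemma \ref{phase}, with $NM$ in place of $N$. We obtain $\Sigma$ of rank at most $2D$, and $\eps\geq e^{-CD}$, where $D=C\omega(K^C)$ does not depend on $M$. By Lemma \ref{gauss}(3) there is $r$ with $r^2\leq CD$ and $\P_\Sigma(|x|>r)\leq\eps/2$.

Write shifts as $(h,k)$ and characters as $e(\xi x/N+\eta y/M)$. Averaging over $y$ shows that $V_f(h,k;\xi,\eta)$ vanishes unless $\eta=\phi(x+h)-\phi(x)$ for some $x$. In that case $\eta\in A-A$, and $\eta$ determines $h$. Parseval's identity therefore gives $\sum_{h,k,\xi}|V_f|^2\leq M$ for each $\eta$.

Let $\eta(x)$ be the last coordinate of $\iota x$, let $p$ be its law under $\P_\Sigma$, and put $Y=(A-A)\cap\{\eta(x):x\in\Sigma,\ |x|\leq r\}$. Cauchy--Schwarz, applied for each $\eta$ separately, yields
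\[\frac\eps2\leq\sum_{\eta\in Y}\Big(\frac{p(\eta)}{\eps NM}\Big)^{1/2}M^{1/2}.\]
We have $\sum_{\eta\in Y}p(\eta)^{1/2}\leq|Y|^{1/2}$. Also $p(\eta)\leq p(0)$ by Lemma \ref{gauss}(2), and $|Y|\leq K^2|A|$. It follows that
\begin{equation}\label{popular}
|Y|\geq e^{-CD}|A|,\qquad p(0)\geq e^{-CD}/|A|.
\end{equation}

The ball of radius $r$ in $\Sigma$ may have far too many points, so we pass to a quotient. Let $\Sigma_0=\ker\eta$, let $\Sigma'$ be a sublattice of $\Sigma_0$ of least determinant, and let $E=\Span\Sigma'$. Since $p(0)=\rho(\Sigma_0)/\rho(\Sigma)$, Lemmas \ref{gauss}(4) and \ref{revmink} give
\[[\Sigma\cap E:\Sigma_0\cap E]\,\rho(\Sigma/E)\leq C^D/p(0)\leq e^{CD}|A|.\]
The index is $1$ or $M$. As $M$ is large, it is $1$, and $\eta$ descends to $\Sigma/E$. The ball of radius $r$ in $\Sigma/E$ has at most $e^{\pi r^2}\rho(\Sigma/E)\leq e^{CD}|A|$ points, and its image contains $Y$.

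Now take the lattice $\{(x,a)\in(\Sigma/E)\times\Z:a\equiv\eta(x)\bmod M\}$, the body $\{|x|\leq r,\ |a|\leq M/2\}$ and the map $(x,a)\mapsto a$. They define a convex progression of rank at most $2D+1$ and size at most $e^{CD}|A|$ containing $Y\subset\Z$. Since $|A+Y|\leq K^3|A|$, \eqref{popular} shows that $e^{CD}$ translates of $Y-Y$ cover $A$. Doubling the body completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{phase}]
In the notation of Definition \ref{theta},
\begin{equation}\label{corr}
\langle f,\theta\rangle=\frac{\E_\Lambda f(x_0+\psi v)e(-q(v))}{N\,\P_\Lambda(\psi v=0)}.
\end{equation}
The denominator is at least $1$ by Lemma \ref{gauss}(2). So the numerator has modulus at least $\delta$, and $N\rho(\Lambda_0)\leq\rho(\Lambda)/\delta$.

Write $q(v+u)-q(v)=Bu\cdot v+q(u)-q(0)$ with $B$ linear. Square the numerator, and insert the expansion $f(x+h)\overline{f(x)}=\sum_\xi V_f(h,\xi)e(\xi x/N)$ and the identity
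\begin{equation}\label{par}
\rho(v)\rho(v+u)=\rho(u/\sqrt2)\,\rho(\sqrt2(v+u/2)).
\end{equation}
Removing the shift $u/2$ by Lemma \ref{gauss}(1), we obtain
\[\delta^2\rho(\Lambda)^2\leq\sum_{u\in\Lambda}\sum_\xi W(u,\xi)|V_f(\psi u,\xi)|,\]
where
\[W(u,\xi):=\rho(u/\sqrt2)\sum_{v\in\Lambda}\rho(\sqrt2v)\,e(\xi\psi(v)/N-Bu\cdot v)\geq0.\]
The total mass of $W$ is thus at least $\delta^2\rho(\Lambda)^2$. Summing first over $\xi$ shows that it is at most $2^{d/2}\rho(\Lambda)N\rho(\Lambda_0)\leq2^{d/2}\rho(\Lambda)^2/\delta$. The mass with $(\psi u,\xi)$ prescribed is at most $2^{d/2}\rho(\Lambda_0)\rho(\Lambda)\leq2^{d/2}\rho(\Lambda)^2/(\delta N)$.

It remains to recognise $W$ as a Gaussian. For $w\in\Lambda_0^*$ define $\xi(w)$ by $\xi(w)\psi(v)/N\equiv w\cdot v\bmod1$ for all $v\in\Lambda$. This identifies $\Lambda_0^*/\Lambda^*$ with $\Z/N\Z$. Put
\[\Sigma=\{(u,w-Bu)/\sqrt2:u\in\Lambda,\ w\in\Lambda_0^*\},\qquad\iota=(\psi u,\xi(w)).\]
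By \eqref{poisson}, the law of $(u,\xi(w))$ under $\P_\Sigma$ is proportional to $W$. Both claims follow.
\end{proof}

\section{Deduction of PGI(3) from PFR}

We keep track of the rank separately, for use in Theorem \ref{main2}. The next proposition completes the proof of Theorem \ref{main1}.

\begin{proposition}\label{forward}
There is an absolute constant $C_0$ with the following property. Let $1\leq n\leq D$ and $D\geq\log K$. Suppose that every finite nonempty $A\subset\Z$ with $|A+A|\leq K^{C_0}|A|$ is covered by $e^D$ translates of a convex progression of rank at most $n$ and size at most $e^D|A|$. Then every $K$-approximate quadratic $e^{-CD}$-correlates with a theta function of genus at most $2n+3$.
\end{proposition}

We deduce this from a converse to Lemma \ref{phase}.

\begin{lemma}\label{integrate}
Let $|f|\leq1$, let $\Lambda$ be a lattice of rank $n\geq1$, and let $\iota=(\psi,\xi):\Lambda\to(\Z/N\Z)^2$ be a homomorphism. Suppose that $\tau>0$ and
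\[\E_\Lambda|V_f(\iota x)|^2\geq\tau,\qquad\P_\Lambda(\psi x=0)\leq\frac1{\tau N}.\]
Then $f$ $C^{-n}\tau^5$-correlates with a theta function of genus $2n+1$.
\end{lemma}

Both proofs use the fact that $|V_f|^2$ is a nonnegative combination of characters of $(\Z/N\Z)^2$. Indeed, let $W_{h,\xi}f(x)=f(x+h)e(-\xi x/N)$. Then $z\mapsto W_z\otimes\overline{W_z}$ is a unitary representation, and $|V_f|^2$ is its diagonal matrix coefficient at $f\otimes\overline f$.

\begin{proof}[Proof of Proposition \ref{forward}]
By the argument of Gowers \cite{Gow}, in the form of \cite[Proposition 5.4]{GTinv}, there is a set $\Gamma\subset(\Z/N\Z)^2$ with distinct first coordinates such that $|\Gamma|\geq K^{-C}N$, $|\Gamma+\Gamma|\leq K^C|\Gamma|$ and $|V_f|\geq K^{-C}$ on $\Gamma$. Take representatives in $[0,N)^2$ and put $A=\{h+N\xi:(h,\xi)\in\Gamma\}$. Then $|A|=|\Gamma|$ and $|A+A|\leq4|\Gamma+\Gamma|$. Apply the hypothesis to get a progression $\phi(B\cap L)$, where we may suppose that $L$ is a lattice of rank exactly $n$.

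By Milman's theorem \cite{Mil} there is a centred ellipsoid $\mathcal E$ such that each of $B,\mathcal E$ is covered by $C^n$ translates of the other. This use of it comes from \cite{Man}. Choose coordinates making $\mathcal E$ the ball of radius $\sqrt n$. A translate of $B$ contains at most $|2B\cap L|$ lattice points, so Lemma \ref{gauss}(3) gives
\[\rho(L)\leq2|\mathcal E\cap L|\leq e^{CD}N.\]
By pigeonholing, at least $e^{-CD}N$ points $z_j=(h_j,\xi_j)$ of $\Gamma$ satisfy $h_j+N\xi_j=a_0+\phi(v_j)$, with $a_0$ fixed and all the $v_j\in L$ in one translate of $\mathcal E$. Define
\begin{gather*}
\Lambda=\{(v,h/N):v\in L,\ h\in\Z,\ h\equiv\phi(v)\bmod N\},\\
\iota(v,h/N)=\big(h,(\phi(v)-h)/N\big)\bmod N.
\end{gather*}
Then $\rho(\Lambda)\leq\rho(\Z)\rho(L)\leq e^{CD}N$. The points $x_j=(v_j-v_1,(h_j-h_1)/N)$ of $\Lambda$ satisfy $|x_j|^2\leq4n+1$ and $\iota x_j=z_j-z_1$. By Lemma \ref{gauss}(1),
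\[\E_\Lambda|V_f(\iota x)|^2\geq\E_\Lambda|V_f(z_1+\iota x)|^2\geq e^{-CD}.\]
The first coordinates $\psi x_j$ are distinct, so Lemma \ref{gauss}(2) gives $1\geq\sum_j\rho(x_j)\P_\Lambda(\psi x=0)$. Thus $\P_\Lambda(\psi x=0)\leq e^{CD}/N$, and Lemma \ref{integrate} applies with rank $n+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{integrate}]
We may take $\Lambda\subset\R^n$. For $x,y\in\Lambda$ put
\begin{gather*}
b(x,y)=\xi(x)\psi(y)/N\in\R/\Z,\qquad\sigma(x,y)=b(x,y)-b(y,x),\\
T(x)=|V_f(\iota x)|^2,\qquad R(x)=\E_\Lambda e(\sigma(x,\cdot)).
\end{gather*}
Both $T$ and $R$ take values in $[0,1]$ and are nonnegative combinations of characters. With $F_z(y)=f(z+\psi y)$ we have, for all $x,y$,
\begin{equation}\label{local}
V_f(\iota x)=\E_{z\in\Z/N\Z}\,e(-\xi(x)z/N)F_z(y+x)\overline{F_z(y)}e(-b(x,y)).
\end{equation}

\emph{Step 1: the form $\sigma$ is biased.} This is a Gaussian version of the symmetry argument of \cite{GTinv}. Average \eqref{local} over $y$, apply Cauchy--Schwarz in $z$, and average over $x$. For some $F=F_z$ we get, after renaming variables,
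\[\tau\rho(\Lambda)^3\leq\sum_{h,x,y}\rho(h)\rho(x)\rho(y)F(x+h)\overline{F(x)F(y+h)}F(y)e(b(h,y-x)).\]
Substitute $h=s-x-y$. For fixed $s$, the unweighted summand is $e(-\sigma(x,y))$ times a $1$-bounded function of $x$ and a $1$-bounded function of $y$. The weight is
\[\rho(s/\sqrt3)\,\rho(x-s/3)\,\rho(y-s/3)\,\rho(x+y-2s/3).\]
The last factor separates by the formula $\rho(v)=\int\rho(\eta)e(\eta\cdot v)\,d\eta$, and the first sums to at most $3^{n/2}\rho(\Lambda)$. So there are $t\in\R^n$ and $1$-bounded $a,a'$ with
\[3^{-n/2}\tau\rho(\Lambda)^2\leq\Big|\sum_{x,y}\rho(x-t)\rho(y-t)a(x)a'(y)e(\sigma(x,y))\Big|.\]
By Cauchy--Schwarz in $y$ and Lemma \ref{gauss}(1), the square of the right side is at most
\[\rho(\Lambda)^2\sum_{x,x'}\rho(x-t)\rho(x'-t)R(x-x')\leq\rho(\Lambda)^4\,\E_\Lambda R.\]
Hence $\E_\Lambda R\geq3^{-n}\tau^2$.

We next need a weak form of the correlation inequality of \cite{RS2}. Since $T(\cdot)R(\cdot+u)\prec TR$, identity \eqref{par} and Lemma \ref{gauss}(1) give
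\[\sum_{u,x}\rho(x)\rho(x+u)T(x)R(x+u)\leq2^{n/2}\rho(\Lambda)\sum_x\rho(\sqrt2x)T(x)R(x).\]
Therefore $\E_\Lambda TR\geq2^{-n/2}\,\E_\Lambda T\;\E_\Lambda R\geq5^{-n}\tau^3$.

\emph{Step 2: a real lift of $\sigma$.} Consider the lattice of rank $2n$
\[\Lambda'=\{(x,w)\in\Lambda\times\R^n:w\cdot y\equiv\sigma(x,y)\bmod1\text{ for all }y\in\Lambda\}.\]
We regard functions on $\Lambda$ as functions on $\Lambda'$. By \eqref{poisson}, the law of $x$ under $\P_{\Lambda'}$ is proportional to $\rho(x)R(x)$. Step 1 now gives
\begin{equation}\label{lifted}
\E_{\Lambda'}T\geq5^{-n}\tau^3,\qquad\P_{\Lambda'}(\psi=0)\leq3^n\tau^{-3}/N.
\end{equation}
For $X=(x,w)$ and $Y=(y,w')$ put $\kappa(X,Y)=\frac12w\cdot y$. If $X,Y\in\Lambda'$, then modulo $1$
\[\kappa(2X,2Y)-\kappa(2Y,2X)\equiv2\sigma(x,y)-2\sigma(y,x)=\sigma(2x,2y).\]
Thus $b-\kappa$ is symmetric modulo $1$ on $\Lambda'':=2\Lambda'$. Using a basis of $\Lambda''$, lift it to a real symmetric bilinear form $\beta$, and put $q(Y)=\frac12\beta(Y,Y)$.

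\emph{Step 3: finding the linear term.} On $\Lambda''$ let $g_z(Y)=F_z(Y)\rho(Y)e(-q(Y))$. For $X\in2\Lambda''$, \eqref{local} gives
\begin{align*}
\E_z\Big|\sum_{Y\in\Lambda''}g_z(Y+X)\overline{g_z(Y)}\Big|
&\geq T(X)^{1/2}\Big|\sum_{Y\in\Lambda''}\rho(Y)\rho(Y+X)e(\kappa(X,Y))\Big|\\
&\geq T(X)^{1/2}\rho(X)\rho(\sqrt2\Lambda'').
\end{align*}
In the last line we used \eqref{par}, translated $Y$ by $X/2\in\Lambda''$, and applied Lemma \ref{gauss}(2) together with $\frac12|X|^2+\frac18|w|^2\leq|X|^2$.

Square and sum over $X$. Parseval's identity on $\Lambda''$ bounds the result above by $\E_z\|\widehat{g_z}\|_4^4\leq\rho(\sqrt2\Lambda'')\max_z\|\widehat{g_z}\|_\infty^2$. So for some $z$,
\[\|\widehat{g_z}\|_\infty^2\geq\rho(\sqrt2\Lambda'')\sum_{X\in4\Lambda'}T(X)\rho(\sqrt2X).\]
Lemma \ref{gauss}(1), applied to each of the $16^n$ cosets of $4\Lambda'$, shows that the last sum is at least $32^{-n}\rho(\Lambda')\E_{\Lambda'}T$. It also shows that $\rho(\Lambda')$, $\rho(\Lambda'')$ and $\rho(\sqrt2\Lambda'')$ agree up to factors $C^n$. By \eqref{lifted} there is therefore $\eta\in\R^{2n}$ with
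\[|\E_{\Lambda''}f(z+\psi Y)e(-q(Y)-\eta\cdot Y)|\geq C^{-n}\tau^{3/2},\qquad\P_{\Lambda''}(\psi=0)\leq C^n\tau^{-3}/N.\]
To make $\psi$ surjective, adjoin to $\Lambda''$ a very long orthogonal basis vector mapping to $1$. This changes both quantities arbitrarily little. The lemma now follows from \eqref{corr}.
\end{proof}

\section{Bracket quadratics}

\textsc{The upper bound.} In Appendix \ref{app} we show that the hypothesis of Proposition \ref{forward} holds with $n=O(\log K)$ and $D=O(\log K\log\log K)$. Theorem \ref{main2}(1) is then a consequence of the following lemma.

\begin{lemma}
If $|f|\leq1$ and $f$ $\delta$-correlates with a theta function of genus $n\geq1$, then $f$ has correlation at least $\frac12\delta(4rn^{3/2})^{-n}$ with a plain bracket quadratic of rank $n$, where $r^2=n+\log(2/\delta)$.
\end{lemma}

\begin{proof}
Use the notation of Definition \ref{theta}. Let $\mu_1,\dots,\mu_n$ be the successive minima of $\Lambda_0^*$. By the theorems of Mahler and Minkowski \cite{Cas}, $\Lambda_0^*$ has a basis with $|b_j^*|\leq n\mu_j$, and $\prod\mu_j\leq n^{n/2}\det\Lambda_0^*$. Apply Lemma \ref{gauss}(4) to the span of the vectors of $\Lambda_0^*$ of length less than $1$. This gives
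\begin{equation}\label{minima}
\rho(\Lambda_0)=\rho(\Lambda_0^*)\det\Lambda_0^*\geq n^{-n/2}\prod_j\max(1,\mu_j).
\end{equation}
Let $(b_j)$ be the dual basis of $\Lambda_0$. Choose $a,v_0\in\Lambda$ with $\psi a=1$ and $\psi v_0=-x_0$. Put $\alpha_j=a\cdot b_j^*$ and $u(x)=\sum_j\{\alpha_jx\}b_j$. Then
\[\theta(x)=\rho(\Lambda_0)^{-1}\sum_{v\in v_0+\Lambda_0}\rho(v+u(x))e(q(v+u(x))).\]
If $|v\cdot b_j^*|>r|b_j^*|+\frac12$ for some $j$, then $|v+u(x)|>r$ for all $x$. By Lemma \ref{gauss}(3), these terms contribute at most $\delta/2$ to $\langle f,\theta\rangle$. There are at most $\prod_j(2r|b_j^*|+2)\leq(4rn^{3/2})^n\rho(\Lambda_0)$ other terms, by \eqref{minima}. So one function $\rho(v+u(x))e(q(v+u(x)))$ has the stated correlation with $f$. Since $\rho$ is an average of linear phases, this function is an average of plain bracket quadratics of rank $n$.
\end{proof}

\textsc{The lower bound.} We now prove Theorem \ref{main2}(2). Brackets can be evaluated one at a time, and this will produce a chain of sublattices of small determinant, one of each rank. A random lattice has no such chain. Precisely, Shapira and Weiss \cite{SW}, using computations of Thunder, show that for large $n$ most lattices $L\subset\R^n$ of determinant $1$ have the following property: for $0<j<n$, each sublattice of rank $j$ has determinant at least $(n/C)^{j(n-j)/2n}$. Fix such an $L$ with $n$ large and even. Its nonzero vectors are longer than $4c_0\sqrt n$, for an absolute $c_0>0$, and
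\begin{equation}\label{rankin}
\det L'\geq n^{n/10}\quad\text{for every }L'\subset L\text{ of rank }n/2.
\end{equation}

Fix $a\in\R^n$ whose multiples are dense in $\R^n/L$. Fix $\zeta\in\R^n$ with $\zeta\cdot\ell\notin\Z$ for all nonzero $\ell\in L$. Take an integer $Q$ large in terms of these choices, and then take $N$ large in terms of everything so far. Let $S$ be the set of integers $0\leq x<Q$ for which $xa$ is within $c_0\sqrt n$ of a point $\ell(x)\in L$. By equidistribution $|S|\geq e^{-Cn}Q$. The bound on short vectors makes $\ell$ a Fre\u{\i}man homomorphism. With $M=\lfloor N/4Q\rfloor$, define
\[f(x+2Qy)=e(y\,\zeta\cdot\ell(x))\qquad(x\in S,\ 0\leq y<M),\]
and let $f=0$ elsewhere on $\Z/N\Z$. An additive quadruple in the support is additive in $x$ and in $y$ separately. The phases therefore cancel on parallelepipeds, and $\|f\|_{U^3}\geq|S|M/N\geq e^{-Cn}$. Thus $f$ is a $K$-approximate quadratic for a suitable $n\asymp\log K$.

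Suppose that $|\langle f,\chi\rangle|\geq e^{-D}$, where $\chi$ has rank $d\leq D$ and $n\leq D\leq n\log n$. It suffices to prove that $D\geq cn\log n$.

\emph{Step 1: fixing the carries.} The definition of $\chi$ provides a lower triangular matrix $J$, with unit diagonal, such that $u(z)$ is the unique point of $I^d$ of the form $J(z\alpha+\beta-p(z))$ with $p(z)\in\Z^d$. Let $w(y)$ be the unique point of $J(2Qy\alpha+\Z^d)$ in $I^d$. Then
\[u(x+2Qy)=u(x)+w(y)+Jk(x,y),\qquad k(x,y)\in\Z^d.\]
Once $k_1,\dots,k_{j-1}$ are known, $k_j$ is determined by two questions of the form ``is $u_j(x)+w_j(y)\leq s$?''.

We use median splitting, a device familiar from communication complexity. Given a rectangle $X\times Y$ and such a question, let $\mu$ be a median of $u_j$ on $X$. Split $X$ according as $u_j$ is less than, equal to or greater than $\mu$. Split $Y$ according as $w_j\leq s-\mu$ or not. The answer is determined on each of the six pieces except $\{u_j<\mu\}\times\{w_j>s-\mu\}$ and $\{u_j>\mu\}\times\{w_j\leq s-\mu\}$. These two occupy at most half of $X\times Y$.

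Start from $S\times[0,M)$ and perform $t$ rounds, in each of which every rectangle is split for its first unanswered question. This gives at most $6^t$ rectangles. For a random point, each round answers its question with conditional probability at least $\frac12$. The proportion of points with a question still unanswered is thus at most $2^{2d}(3/4)^t$, which is below $\frac12e^{-D}$ for some $t\leq CD$. Hence there is a rectangle on which $k$ is constant and $|\sum f\overline\chi|\geq e^{-CD}QM$.

\emph{Step 2: a linear relation.} On this rectangle the phase of $\chi$ is $Bu(x)\cdot w(y)$, for a real matrix $B$, plus a function of $x$ and a function of $y$. Write
\[Bu(x)=(J^{-1})^{\mathsf T}m(x)+r(x),\qquad m(x)\in\Z^d,\ r(x)\in I^d.\]
Then $Bu(x)\cdot w(y)\equiv2Qy\,\alpha\cdot m(x)+r(x)\cdot w(y)$ modulo $1$. The Taylor series of $e(-r\cdot w)$ writes it on $I^d\times I^d$ as a sum of products of a function of $r$ and a function of $w$, with sup norms summing to at most $e^{\pi d/2}$. So for some $1$-bounded $b$,
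\[\sum_{x\in S}\big|\E_{0\leq y<M}\,b(y)e\big((\zeta\cdot\ell(x)-2Q\alpha\cdot m(x))y\big)\big|\geq e^{-CD}Q.\]
As in \cite{GT} we now use the large sieve: $\sum_i|\E_yb(y)e(t_iy)|^2\leq C$ whenever the $t_i\in\R/\Z$ are $1/M$-separated. It yields $t_0$ and a set $X\subset S$ with $|X|\geq e^{-CD}Q$ such that
\begin{equation}\label{sieve}
\|\zeta\cdot\ell(x)-2Q\alpha\cdot m(x)-t_0\|_{\R/\Z}\leq1/M\qquad(x\in X).
\end{equation}

Put $v(x)=(x,p_1(x),\dots,p_d(x),m_d(x),\dots,m_1(x))\in\Z^{2d+1}$, with coordinates $v_0,\dots,v_{2d}$. The conditions $u(x),r(x)\in I^d$ provide real linear forms
\[\lambda_j(v)=v_j+\sum_{i<j}a_{ij}v_i\qquad(1\leq j\leq2d)\]
with $|\lambda_j(v(x)-v(x'))|\leq1$ for all $x,x'\in X$. After an integral triangular change of coordinates with unit diagonal, we may assume that $|a_{ij}|\leq1$.

Fix $x_0\in X$, and let $\Lambda$ be the group generated by the vectors $v(x)-v(x_0)$, $x\in X$. Their entries are bounded in terms of $n$ and $Q$ alone. By Cramer's rule, the relations among them are spanned over $\Q$ by integer relations $(c_x)$ that are similarly bounded. For such a relation, \eqref{sieve} shows that $\ell_*=\sum c_x(\ell(x)-\ell(x_0))$ satisfies $\|\zeta\cdot\ell_*\|_{\R/\Z}\leq2\sum|c_x|/M$. But $\ell_*$ lies in a finite subset of $L$ independent of $N$ and $\chi$, so $\ell_*=0$ when $N$ is large. Consequently there is a homomorphism $\phi:\Lambda\to L$ with
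\[\phi(v(x)-v(x_0))=\ell(x)-\ell(x_0)\qquad(x\in X).\]

\emph{Step 3: a chain of sublattices.} Make $\Lambda$ a Euclidean lattice by the embedding
\[v\mapsto\big(v_0/Q,\ \lambda_1(v),\dots,\lambda_{2d}(v),\ \phi(v)-v_0a\big).\]
Its $|X|$ generators have squared length at most $CD$, so $\rho(\Lambda)\geq e^{-CD}Q$. By Lemma \ref{revmink}, some sublattice $\Lambda'$ has $\det\Lambda'\leq e^{CD}/Q$.

For $1\leq j\leq2d+1$ let $\Lambda_j=\{v\in\Lambda':v_0=\dots=v_{j-1}=0\}$. The rank drops by at most one at each step. The coordinate $\lambda_j$ is integer-valued on $\Lambda_j$ with kernel $\Lambda_{j+1}$, so $\det\Lambda_j\geq\det\Lambda_{j+1}$. The same reasoning shows that \emph{every} sublattice of $\Lambda$ on which $v_0$ vanishes has determinant at least $1$.

As $Q$ is large, $\Lambda'\neq\Lambda_1$. Let $v$ generate $\Lambda'$ modulo $\Lambda_1$, and let $\Delta$ be its distance from $\Span\Lambda_1$. Then $\det\Lambda'=\Delta\det\Lambda_1$ and $\Delta\geq|v_0|/Q$. Hence
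\begin{equation}\label{three}
\det\Lambda_1\leq e^{CD},\qquad1\leq|v_0|\leq e^{CD},\qquad\Delta\leq e^{CD}/Q.
\end{equation}
On $\Lambda_1$ the map $\phi$ is a coordinate projection with discrete image. Therefore
\begin{equation}\label{chain}
\det\phi(\Lambda_j)\leq\frac{\det\Lambda_j}{\det(\Lambda_j\cap\ker\phi)}\leq e^{CD}\qquad(j\geq1).
\end{equation}

We claim that $\phi(\Lambda_1)$ has rank $n$. If not, its span $E$ is a proper subspace, and by \eqref{three} the point $v_0a$ lies within $e^{CD}/Q$ of the closed proper subgroup $L+E$. By \eqref{three} and \eqref{chain}, the pair $(v_0,E)$ belongs to a finite set depending only on $L$. For each such pair $v_0a\notin L+E$, since the multiples of $v_0a$ are dense modulo $L$. This is a contradiction for large $Q$.

The ranks of the $\phi(\Lambda_j)$ thus fall from $n$ to $0$ in steps of at most one, and one of them equals $n/2$. Comparing \eqref{chain} with \eqref{rankin} gives $D\geq cn\log n$. This completes the proof of Theorem \ref{main2}.\qed

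\appendix
\section{Progressions of logarithmic rank}\label{app}

We need Raghavan's theorem \cite{Rag} with the rank reduced from $O(\log K\log\log K)$ to $O(\log K)$. The proof follows his plan, which builds on \cite{GGMT} and on work of Sanders: minimise an entropy functional to obtain slow growth, and then pass to a Bohr set. The extra input is the theorem of \cite{GMT,GGMT} that a finite subset of $\Z^m$ with doubling at most $K$ has a subset of relative size at least $K^{-C}$ and affine dimension at most $C\log K$.

\begin{proposition}
If $A\subset\Z$ is finite and nonempty and $|A+A|\leq K|A|$, then $A$ is covered by $K^{C\log\log K}$ translates of a convex progression of rank at most $C\log K$ and size at most $K^{C\log\log K}|A|$.
\end{proposition}

\begin{proof}
We may assume that $k=\log K$ is large. Put $D=k\log k$ and $\eta=1/\log k$. Write $H$ for entropy and $I(\,;\,)$ for mutual information.

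\emph{Slow growth.} Choose independent $A$-valued $Y_1,Y_2$ minimising $H(Y)-(1+\eta)\overline H$, where $Y=Y_1+Y_2$ and $\overline H=\frac12(H(Y_1)+H(Y_2))$. Comparison with uniform variables gives
\[(H(Y)-\overline H)+\eta(\log|A|-\overline H)\leq k.\]
Both terms are nonnegative, so $H(Y)-\overline H\leq k$ and $H(Y_1)\geq\log|A|-2D$. If $(Y_1,W_1)$ and $(Y_2,W_2)$ are independent pairs, comparison with the conditioned variables gives
\[I(Y;W_1,W_2)\leq\tfrac12(1+\eta)\big(I(Y_1;W_1)+I(Y_2;W_2)\big).\]
Let $S_m$ be a sum of $m$ independent copies of $Y$, and let $\Delta(m)=H(S_{m+1})-H(S_m)$. By submodularity, $\Delta$ is nonincreasing and $\Delta(1)\leq2(H(Y)-\overline H)\leq2k$.

Take $W_1=Y_1+S_m$ and $W_2=Y_2+Y_1'+S_m'$, with all summands independent and primes denoting copies. The two informations on the right sum to $\Delta(m)$. The left side is at least $I(Y;W_1+W_2+Y_2')=\Delta(2m+1)$. Thus $\Delta(2m+1)\leq\frac12(1+\eta)\Delta(m)$, and so $\Delta(m)\leq Ck/m$ for $m\leq2k^8$. For $S=S_{\lceil k^8\rceil}$ we conclude that
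\[H(S)\leq\log|A|+CD,\qquad I(Y_1;Y_1+S)\leq Ck^{-7}.\]

\emph{Almost periods.} Let $p$ be the law of $S$, let $g=\sqrt p$, and put $P_r=\{x:\|g(\cdot+x)-g\|_{\ell^2}\leq r\}$. Then $P_r+P_s\subset P_{r+s}$. The information $I(Y_1;Y_1+S)$ is the mean relative entropy of $y+S$ with respect to $Y_1+S$, and relative entropy dominates the squared $\ell^2$ distance between square roots. By Markov's inequality there is $A'\subset A$ with $\P(Y_1\in A')\geq\frac12$ and $A'-A'\subset P_{k^{-3}}$. Since $H(Y_1)\leq\log2+\frac12\log(|A'||A|)$, we have $|A'|\geq e^{-CD}|A|$.

Let $p_1$ be the law of $Y_1$. Since $p$ is an average of translates of $p_1$, convexity gives
\[\sum p\log_+(|A|p)\leq\sum p_1\log_+(|A|p_1)\leq2D+1.\]
With the bound on $H(S)$ this yields $\sum p\log_+(1/(|A|p))\leq CD$. By Markov's inequality, $S$ lies with probability at least $0.99$ in a set $\Omega$ of size at most $e^{CD}|A|$. The autocorrelation of $g1_\Omega$ is nonnegative, is at least $\frac12$ on $P_{1/2}$, and has total sum at most $|\Omega|$. Hence $|P_{1/2}|\leq e^{CD}|A|$.

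\emph{A Bohr set.} By pigeonholing there is $r\in[\frac1{100},\frac1{50}]$ with $|P_{r+k^{-3}}|\leq(1+1/k)|P_r|$. Let $U$ be the set of $\alpha\in\R/\Z$ with $|\E_{x\in P_r}e(\alpha x)|\geq\frac12$, and put
\[B_t=\{x\in\Z:\|\alpha x\|_{\R/\Z}\leq t\text{ for all }\alpha\in U\}.\]
If $y\in P_{k^{-3}}$ and $\alpha\in U$, translating $P_r$ by $y$ shows that $|e(\alpha y)-1|\leq4/k$. So $A'-A'\subset B_{1/k}$. On the other hand,
\[\|g(\cdot+x)-g\|_{\ell^2}^2=\int|e(\alpha x)-1|^2\,d\nu(\alpha),\]
where $d\nu=|\widehat g|^2d\alpha$ is a probability measure. Averaging over $x\in P_r$ gives $\nu(U)\geq1-r^2$, and the same identity then gives $B_{1/20}\subset P_{1/2}$. Thus $|B_{1/20}|\leq e^{CD}|B_{1/k}|$. Pigeonholing over dyadic scales, we find $t\in[\frac1k,\frac1{40}]$ with $|B_{2t}|\leq e^{Ck}|B_t|$.

\emph{Reducing the rank.} The map $\Phi(x)=(\{\alpha x\})_{\alpha\in U}\in\ell^\infty(U)$ is injective, because $U$ has positive measure. It satisfies $\Phi(x+y)=\Phi(x)+\Phi(y)$ for $x,y\in B_t$. Hence $\Phi(B_t)$ has doubling at most $e^{Ck}$, and it generates a free abelian group. By the theorem quoted above, there is $B'\subset B_t$ with $|B'|\geq e^{-Ck}|B_t|$ such that $\Phi(B')-\Phi(B')$ spans a real space $E$ of dimension at most $Ck$.

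Let $\Lambda$ consist of those $w\in E$ for which there is an integer $x$, necessarily unique, with $w_\alpha\equiv\alpha x\bmod1$ for all $\alpha\in U$. The homomorphism $w\mapsto x$ maps $\{w\in\Lambda:\|w\|_\infty\leq2t\}$ injectively into $B_{2t}$. So $\Lambda$ is a lattice, and we have a convex progression of rank at most $Ck$ and size at most $e^{CD}|A|$ containing $B'-B'$. Finally, $A$ is covered by $e^{CD}$ translates of $A'-A'\subset B_t$, and $B_t$ is covered by $e^{Ck}$ translates of $B'-B'$.
\end{proof}

\end{document}
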